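\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title[Sharp Area Rigidity]{Sharp Area Rigidity for Lagrangian and
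Coisotropic Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed Lagrangian submanifold of the ball of capacity
$c$ in $\C^n$, $n\geq 2$, bounds a holomorphic disc of area at most $c/2$.
No assumption is made on its topology, and the bound is attained. The same
bound holds for leaf-wise loops on regular coisotropic submanifolds of
codimension at least three. When the fundamental class of the Lagrangian is
detected by its fundamental group and its universal cover is spin, we
obtain the sharp bound in every convex toric domain. The proofs combine
Gromov's equation, moment conditions on the energy density and the
Borsuk--Ulam theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
A closed Lagrangian submanifold of $\C^n$ bounds a non-constant
holomorphic disc, \cite{Gr}. Two kinds of rigidity grew out of this
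theorem: restrictions on the Maslov indices of loops, and restrictions on
the symplectic areas they bound. Both extend to coisotropic submanifolds.
Ginzburg showed in \cite{Gi2} that a displaceable, stable coisotropic
submanifold carries a leaf-wise loop with controlled Maslov index whose
area is positive and essentially bounded by the displacement energy; see
also \cite{Gi1}. Without stability the index statement fails, since
$S^1\times S^2$ has a Lagrangian embedding into $\C^3$ with zero Maslov
class, \cite{EEMS}. This paper is about the area. We ask how small a disc
the submanifold must bound if it fits into a given domain, and we answer
this question for arbitrary closed Lagrangian submanifolds of the ball.

Let $c$ be the capacity of the ball. The general upper bound known so far
is $c$. It comes from Gromov's argument, \cite{Si}, or from the
displacement energy, \cite{Ch,Po}, and it does not distinguish the ball
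from the cylinder. For regular coisotropic submanifolds the same bound is
due to Ziltener, \cite{Zi1}. Swoboda and Ziltener, \cite{SZ}, turned the
minimal area into a family of symplectic capacities, and in the Lagrangian
case the value on the ball was known to lie between $c/2$ and $c$. We show
that it is $c/2$.

More is known under topological hypotheses. Cieliebak and Mohnke,
\cite{CM}, obtained the sharp bound $c/n$ for tori, and more generally for
Lagrangians with a metric of non-positive curvature. They also conjectured
the answer for tori in ellipsoids; see \cite{Fa,Pe} for later work on toric
domains. These arguments use neck-stretching, and they depend on a control
of the Morse indices of closed geodesics which is not available for a
general manifold. Our second result extends the sharp bounds to a much
larger class, which includes all aspherical manifolds. For recent
restrictions of a different kind, obtained by string topology, see
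\cite{Li1,Li2}.

The proofs go back to the equation $\bp u=v$ on the unit disc used in
\cite{Gr}. The new step is to require that the first $k-1$ moments of the
energy density of $u$ vanish. By positivity of the Fej\'er kernel, a disc
bubble can then take at most $1/k$ of the total energy. The moment
conditions are equivariant under rotations of the disc, and a Borsuk--Ulam
argument shows that bubbling still has to occur. Only classical
transversality is needed.

\subsection{Area rigidity in the ball}
All submanifolds are smooth, closed and connected. We equip $\C^n$ with its
standard symplectic form $\omega$ and its standard complex structure, and
set
$$
B^{2n}(c)=\{z\in\C^n\mid \pi|z|^2\leq c\}.
$$
For a Lagrangian submanifold $L$, let $\hbar(L)$ be the least area of a
non-constant holomorphic disc with boundary on $L$.

\begin{Theorem}\label{thm:ball}
Let $L\subset B^{2n}(c)$ be a closed Lagrangian submanifold, $n\geq 2$.
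Then
$$
\hbar(L)\leq c/2 .
$$
\end{Theorem}

\begin{Example}\label{ex:sharp}
Let $L=\{e^{i\theta}x\mid \theta\in\R,\ x\in\R^n,\ \pi|x|^2=c\}$. This is a
Lagrangian copy of $(S^1\times S^{n-1})/\Z_2$ in $B^{2n}(c)$, and the areas
bounded by its loops form the group $(c/2)\Z$; cf.\ \cite{SZ}. Thus the
theorem is sharp for every $n\geq 2$. It also follows that the minimal
positive area of a loop, maximized over all closed Lagrangian submanifolds
of the ball, is exactly $c/2$. For the cylinder
$B^2(c)\times\C^{n-1}$ the corresponding number is $c$.
\end{Example}

A coisotropic submanifold is called \emph{regular} if the leaves of its
characteristic foliation $\FF$ are the fibers of a smooth fiber bundle.
Every Lagrangian submanifold is regular. A regular submanifold need not be
stable.

\begin{Theorem}\label{thm:coiso}
Let $M\subset B^{2r}(c)\times\C^{n-r}$ be a closed, regular coisotropic
submanifold with $\dim M\leq 2r-3$. Then there is a loop $\gamma$ tangent
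to $\FF$ such that
$$
0<\Area(\gamma)\leq c/2 .
$$
If $M$ is Lagrangian, then $\hbar(M)\leq c/2$.
\end{Theorem}

For $r=n$, the hypothesis says that $M$ lies in the ball and has
codimension at least three. For a Lagrangian submanifold, it is enough to
confine slightly more than one half of the complex coordinates.

\begin{Example}\label{ex:threshold}
Some condition on the dimension is necessary. On the sphere
$\p B^{2n}(c)$ the least positive area of a leaf-wise loop is $c$.
Likewise, the Lagrangian submanifold
$$
\{(e^{i\theta}x,\bar x)\mid \theta\in\R,\ x\in\p B^{2r}(c)\}
\subset B^{2r}(c)\times\C^r
$$
has area group $c\Z$. Multiplying it by circles of area $c$, we see that
the conclusion of Theorem \ref{thm:coiso} fails for Lagrangians whenever
$n\geq 2r$, while it holds for $n\leq 2r-3$.

The constant $c/2$ is also attained in the non-Lagrangian case. The pairs
$(x,y)$ of Hermitian orthogonal vectors with $\pi|x|^2=\pi|y|^2=c/2$ form a
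regular coisotropic submanifold of codimension four in the ball. Its leaves
are the orbits of $U(2)$, and its area group is $(c/2)\Z$.
\end{Example}

\subsection{The role of the fundamental group}
The bound improves when much of the cohomology of $L$ comes from
$\pi_1(L)$.

\begin{Definition}
Let $q(L)$ be the largest integer $q$ with the following property: for some
connected, oriented, finite cover $L'$ of $L$, some class in
$H^q(\pi_1(L');\Z)$ has non-zero image in $H^q(L';\Q)$.
\end{Definition}

We have $q(L)=\dim L$ when $L$ is aspherical, and more generally when a
finite cover of $L$ has a map of non-zero degree to a closed aspherical
manifold. A class as in the definition survives in every further finite
cover.

\begin{Theorem}\label{thm:pi1}
Let $L\subset\C^n$ be a closed Lagrangian submanifold such that $w_2(L)$
vanishes on $\pi_2(L)$. Then, for all $\theta_1,\ldots,\theta_n\geq0$ with
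$\sum\theta_j=1$,
\begin{equation}\label{eq:pi1}
\hbar(L)\leq\Big(1+\frac{n-q(L)}{2}\Big)\max_{z\in L}
\sum_{j=1}^n\theta_j\,\pi|z_j|^2 .
\end{equation}
\end{Theorem}

Let $\Omega\subset[0,\infty)^n$ be a compact convex set which is closed
under decreasing the coordinates. Set
$X_\Omega=\{z\mid(\pi|z_1|^2,\ldots,\pi|z_n|^2)\in\Omega\}$, and let
$\delta(\Omega)$ be the largest $t$ with $(t,\ldots,t)\in\Omega$.

\begin{Corollary}\label{cor:toric}
Let $L\subset X_\Omega$ be as in Theorem \ref{thm:pi1}, with $q(L)=n$. Then
$\hbar(L)\leq\delta(\Omega)$. In particular, $\hbar(L)\leq c/n$ in
$B^{2n}(c)$, and $\hbar(L)\leq(1/a_1+\cdots+1/a_n)^{-1}$ in the ellipsoid
$\{\sum\pi|z_j|^2/a_j\leq1\}$.
\end{Corollary}

The product of $n$ circles of area $\delta(\Omega)$ shows that this is
sharp. For tori, the bound in the ball is the theorem of \cite{CM} and the
bound in the ellipsoid is the one conjectured there; we make no claim of
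priority for tori. The corollary needs no orientability or spin assumption
when $L$ is aspherical. It also applies to flexible examples such as the
Lagrangian embeddings of $T^3\#(S^1\times S^2)$ from \cite{EEMS}.

In the projective space the area bounds lead back to Maslov class rigidity.
We normalize the Fubini--Study form so that a line has area one.

\begin{Corollary}\label{cor:cpn}
Every closed Lagrangian submanifold $L\subset\CP^n$ bounds a non-constant
holomorphic disc of area at most $1/2$. If $w_2(L)$ vanishes on
$\pi_2(L)$, it also bounds one of area at most $(n+2-q(L))/(2n+2)$. When,
in addition, $L$ is monotone, the Maslov index of the latter disc lies in
$[1,\,n+2-q(L)]$.
\end{Corollary}

The first bound is attained by $\RP^n$ and the second by the Clifford
torus. The existence of a \emph{smooth} disc with area in $(0,1/2]$ is due
to Ziltener, \cite{Zi2}. So is the case of the round sphere in the next
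corollary.

\begin{Corollary}\label{cor:chord}
Let $X\subset B^{2n}(c)$, $n\geq2$, be a smooth star-shaped domain. Then
every closed Legendrian submanifold of $\p X$ has a Reeb chord of length at
most $c/2$.
\end{Corollary}

\begin{Remark}
Some questions remain open. We do not know whether Theorem \ref{thm:coiso}
holds for all regular submanifolds of codimension two in the ball, or for
Lagrangians with $n=2r-2$ or $n=2r-1$ in general. We do not claim that
\eqref{eq:pi1} is sharp when $q(L)<n$. Outside the monotone case, our
method gives no information on the Maslov index of the disc.
\end{Remark}

\begin{Remark}
Several ingredients are borrowed. Rotational symmetry and Fourier modes of
higher order are used here in the spirit of the Ekeland--Hofer capacities,
\cite{EH}. The moment conditions play the role of the tangency constraint
in \cite{CM}. The contradiction at the end of each proof is a bordism
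argument of Conner--Floyd type, \cite{CF}. The passage from a regular
coisotropic submanifold to a Lagrangian one is taken from \cite{Zi1}.
\end{Remark}

\section{Preliminaries}

\subsection{Regular coisotropic submanifolds}\label{sec:regular}
Let $M\subset\C^n$ be regular, with leaf space $Y$ and projection
$\rho\colon M\to Y$. The closed manifold $Y$ has a symplectic form
$\omega_Y$ with $\rho^*\omega_Y=\omega|_M$. Set
$$
W=\C^n\times Y,\qquad \omega_W=\omega\oplus(-\omega_Y),\qquad
\Lambda=\{(x,\rho(x))\mid x\in M\}.
$$
Then $\Lambda$ is a Lagrangian submanifold of $W$ of dimension $d=\dim M$.
When $M$ is Lagrangian, $Y$ is a point and $\Lambda=M$.

\begin{Lemma}\label{lem:areas}
The $\omega_W$-area of a disc with boundary on $\Lambda$, or of a sphere in
$W$, equals $\Area(\gamma)$ for some loop $\gamma$ tangent to $\FF$.
\end{Lemma}

\begin{proof}
A sphere is a disc with constant boundary, so it suffices to consider a
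disc $u=(u',u'')$. The map $u''$ is a contraction of the loop
$\rho\circ u'|_{\p D}$. Lift it to a homotopy in $M$ from $u'|_{\p D}$ to a
loop $\gamma$ in one leaf. The $\omega$-area of this homotopy is the
$\omega_Y$-area of $u''$. Hence
$\Area(\gamma)=\int u'^*\omega-\int u''^*\omega_Y$.
\end{proof}

Fix $J=i\oplus J_Y$, where $J_Y$ is compatible with $-\omega_Y$ and is
chosen so that all simple $J_Y$-holomorphic spheres are regular,
\cite[Theorem 3.1.6]{MS}. Let $\hbar\in(0,\infty]$ be the least area of a
non-constant $J$-holomorphic sphere in $W$ or disc with boundary on
$\Lambda$. By Gromov compactness, it is attained when finite. Holomorphic
spheres in $W$ are constant in the factor $\C^n$.

\subsection{Conventions and standard facts}

\subsubsection{The energy measure}
Let $D$ be the closed unit disc with coordinate $\zeta=s+it$. For
$u\colon D\to W$, set
$$
\p_Ju=\tfrac12(u_s-Ju_t),\qquad \bp_Ju=\tfrac12(u_s+Ju_t),\qquad
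\sigma_u=|\p_Ju|^2\,ds\,dt .
$$
Thus $\sigma_u$ is a positive measure on $D$, and
\begin{equation}\label{eq:identity}
\int_Du^*\omega_W=\sigma_u(D)-\|\bp_Ju\|_{L^2}^2 .
\end{equation}

\subsubsection{Compactness}\label{sec:compactness}
We use Gromov compactness in the following form; see \cite{Fr,Gr} and
\cite[Chapters 4 and 5]{MS}. Let $u_i\colon(D,\p D)\to(W,\Lambda)$ solve
$\bp_Ju_i=f_i(\zeta,u_i)$, where $f_i\to f$ in $C^\infty$. Assume that the
images of $u_i$ and the numbers $\sigma_{u_i}(D)$ are uniformly bounded.
Then a subsequence converges, in $C^\infty$ away from a finite set
$\{\zeta_j\}\subset D$, to a solution $u$ of $\bp_Ju=f(\zeta,u)$, and
$$
\sigma_{u_i}\to\sigma_u+\sum_j a_j\delta_{\zeta_j}
$$
weakly. Here $a_j\geq\hbar$ is the total area of a tree of $J$-holomorphic
bubbles attached to $u$ at $\zeta_j$. Only spheres occur at interior
points, and the total homology class is preserved. If there are no
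bubbles, the convergence is smooth on all of $D$.

\subsubsection{Index and orientation}\label{sec:index}
The linearized operator at $u\colon(D,\p D)\to(W,\Lambda)$ has index
$d+\mu(u)$, where $\mu$ is the Maslov index, \cite[Theorem C.1.10]{MS}.
Consider a loop of Cauchy--Riemann operators on $D$ with oriented totally
real boundary conditions. The boundary conditions form a vector bundle over
the torus $S^1\times\p D$. If $w_2$ of this bundle vanishes, the
determinant line is orientable over the loop; see \cite[Section 8.1]{FOOO}
or \cite[Theorem 1.1]{Ge}.

\subsubsection{Steenrod powers}\label{sec:steenrod}
Let $p$ be an odd prime and $G=\Z_p$. Let $\tau\in H^1(BG;\F_p)$ and
$b\in H^2(BG;\F_p)$ be generators. If $G$ acts linearly and freely on
$S^{2N-1}$, then $\tau b^{N-1}$ generates the top cohomology of the lens
space $S^{2N-1}/G$. The Euler class of a non-trivial one-dimensional
complex representation of $G$ is a non-zero multiple of $b$.

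For a finite complex $X$ and $\beta\in H^h(X;\F_p)$, there is a class
$P(\beta)\in H^{ph}_G(X^p;\F_p)$, where $G$ permutes the factors
cyclically. Its restriction to the diagonal is
\begin{equation}\label{eq:steenrod}
\kappa\,\beta\, b^{(p-1)h/2}+\cdots\ \in\ H^*(X\times BG;\F_p),
\qquad\kappa\neq0,
\end{equation}
where the omitted terms have degree greater than $h$ along $X$; see
\cite[Chapter VII]{SE}.

\section{Proofs of the main theorems}

\subsection{Gromov's equation with moment conditions}
We work in the setting of Section \ref{sec:regular}. Fix non-negative
integers $m_1,\ldots,m_n$ with $|m|:=\sum m_j>0$, and set
$$
E=\max_{z\in M}\sum_{j=1}^n m_j\,\pi|z_j|^2 .
$$
Let $V=\C^{|m|}$, with coordinates $v_{jl}$ for $1\leq l\leq m_j$. For
$v\in V$, let $F_v\colon D\to\C^n$ be the map whose $j$th component is
$\sum_l v_{jl}\bar\zeta^{\,l}$. We study pairs $(u,v)$, where
$u\colon(D,\p D)\to(W,\Lambda)$ is homotopic to a constant map and
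\begin{equation}\label{eq:gromov}
\bp_Ju=(\bp F_v,0)+\nu(v,\zeta,u(\zeta)).
\end{equation}
Here $\nu(v,\zeta,w)\in T_wW$ is a smooth perturbation, and $\|\nu\|$
denotes its $\sup$-norm.

\subsubsection{Energy bounds}

\begin{Lemma}\label{lem:energy}
There is a constant $C$ with the following property. If $\|\nu\|\leq1$,
then every solution of \eqref{eq:gromov} has $|v|\leq C$, has image in a
fixed compact set, and satisfies
$$
\sigma_u(D)=\|\bp_Ju\|_{L^2}^2\leq E+C\|\nu\| .
$$
\end{Lemma}

\begin{proof}
The equality follows from \eqref{eq:identity}, since $u$ is null-homotopic.
Write the $\C^n$-component of $u$ as $u'=F_v+f+g$. Here $f$ is the Cauchy
transform of the $\C^n$-component of $\nu$ along $u$, so that
$|f|\leq2\|\nu\|$, and $g$ is holomorphic. Then $v_{jl}$ is the coefficient
of $e^{-il\theta}$ in the Fourier series of $u'_j-f_j$ on $\p D$. Since
$u'(\p D)\subset M$, Bessel's inequality gives
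$$
\|\bp F_v\|_{L^2}^2=\pi\sum_{j,l}l\,|v_{jl}|^2
\leq\frac1{2\pi}\int_0^{2\pi}\sum_j m_j\,\pi|u'_j-f_j|^2\,d\theta
\leq E+C'\|\nu\|
$$
for a constant $C'$. This bounds $v$ and $\|\bp_Ju\|_{L^2}$ as required.
The maximum principle, applied to $g$, bounds the image of $u$.
\end{proof}

The next elementary inequality is the reason for imposing moment
conditions.

\begin{Lemma}\label{lem:fejer}
Let $\sigma$ be a finite positive measure on $D$, let $\zeta_0\in\p D$, and
let $k\geq1$. Then
$$
k\,\sigma(\{\zeta_0\})\leq\sigma(D)
+2\sum_{l=1}^{k-1}\Big|\int_D\zeta^l\,d\sigma\Big| .
$$
\end{Lemma}

\begin{proof}
The function $K(\zeta)=1+2\sum_{l=1}^{k-1}(1-l/k)\operatorname{Re}\zeta^l$
is harmonic. On $\p D$ it equals $|1+\zeta+\cdots+\zeta^{k-1}|^2/k$. Hence
$K\geq0$ on $D$ and $K(1)=k$. Now integrate $K(\bar\zeta_0\zeta)$ against
$\sigma$.
\end{proof}

\subsubsection{Symmetry}
Fix a prime $p>\max m_j$ and an integer $k$ with $1\leq k\leq p$. Let
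$G\cong\Z_p$ be the group of $p$th roots of unity. It acts by
$$
(g\cdot u)(\zeta)=u(g\zeta),\qquad (g\cdot v)_{jl}=g^{-l}v_{jl},
$$
and the action on $V\setminus\{0\}$ is free. Define the moments
$$
\Psi(u)=\Big(\int_D\zeta^l\,d\sigma_u\Big)_{l=1}^{k-1}\in\C^{k-1}.
$$
The map $\Psi$ is smooth on the Banach manifold of $W^{1,4}$-maps. It is
equivariant if $g$ acts on the $l$th coordinate of $\C^{k-1}$ by $g^{-l}$.
None of these $k-1$ characters is trivial.

\begin{Lemma}\label{lem:small}
Let $\nu=0$ and let $\eps>0$ be small. Then the solutions of
\eqref{eq:gromov} with $|v|\leq\eps$ are regular and satisfy
$\sigma_u(D)<\hbar$. They form a smooth family $(u_{x,v},v)$ parametrized
by $(x,v)\in\Lambda\times\{|v|\leq\eps\}$, with
$$
u_{x,0}\equiv x\quad\text{and}\quad u_{x,g\cdot v}=g\cdot u_{x,v}.
$$
\end{Lemma}

\begin{proof}
We have $\sigma_u(D)=\|\bp F_v\|^2_{L^2}$. Hence the solutions with $v=0$
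are the constant maps. For small $v$ there is not enough energy for a
bubble, so the solutions converge smoothly to constants as $v\to0$. The
linearization at the constant map $x$ is the standard Cauchy--Riemann
operator with constant boundary condition $T_x\Lambda$. It is onto and its
kernel is $T_x\Lambda$. By the implicit function theorem, the projection
$(u,v)\mapsto v$ is a proper equivariant submersion over a small ball.
Radial parallel transport for a $G$-invariant connection gives the required
parametrization.
\end{proof}

Fix such an $\eps$. An \emph{admissible perturbation} is a pair
$(\nu,\eta)$ of the following kind.
\begin{itemize}
\item The term $\nu$ vanishes for $|v|\leq\eps$ and satisfies
$\nu(g\cdot v,\zeta,w)=\bar g\,\nu(v,g\zeta,w)$, where complex scalars act
through $J$.
\item The map $\eta\colon V\to\C^{k-1}$ is smooth and equivariant.
\end{itemize}
Let $\MM$ be the space of solutions $(u,v)$ of \eqref{eq:gromov} such that
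\begin{equation}\label{eq:moments}
|v|\geq\eps\quad\text{and}\quad\Psi(u)=\eta(v).
\end{equation}
The group $G$ acts freely on $\MM$.

\subsubsection{Compactness and transversality}

\begin{Lemma}\label{lem:compact}
Assume that $\hbar>E/k$ and that $(\nu,\eta)$ is sufficiently $C^0$-small.
Then no sequence in $\MM$ develops a bubble at a point of $\p D$. If $Y$ is
a point, $\MM$ is compact.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:energy}, Section \ref{sec:compactness} applies to any
sequence in $\MM$. The limit of the measures $\sigma_{u_i}$ has mass at
most $E+C\|\nu\|$, and its first $k-1$ moments are bounded by $\|\eta\|$.
By Lemma \ref{lem:fejer}, each of its atoms on $\p D$ has mass at most
$$
\frac{E+C\|\nu\|}{k}+2\|\eta\|,
$$
which is less than $\hbar$. So there is no bubble at a boundary point. If
$Y$ is a point, there are no spheres, and hence no bubbles at all.
\end{proof}

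\begin{Lemma}\label{lem:transv}
For a generic admissible perturbation, $\MM$ is a smooth manifold of
dimension $d+2|m|-2(k-1)$. Its boundary is the transversely cut out zero
set of the equivariant map $(x,v)\mapsto\Psi(u_{x,v})-\eta(v)$ on
$\Lambda\times\{|v|=\eps\}$.
\end{Lemma}

\begin{proof}
We take the perturbations in the usual Banach spaces of smooth functions;
see \cite[Section 3.2]{MS}. If $v\neq0$, the points $g\cdot v$ are
distinct. Hence equivariance does not restrict the value $\eta(v)$. When
$|v|>\eps$, it does not restrict $\nu$ near $\{v\}\times D\times W$ either.
The graph of $u$ is embedded in $D\times W$, so the variations of $\nu$
give a dense set of right-hand sides in the linearization of
\eqref{eq:gromov}. Thus the universal linearized operator of
\eqref{eq:gromov} and \eqref{eq:moments} is onto when $|v|>\eps$. For
$|v|=\eps$ it is onto, even with $v$ held fixed, by Lemma \ref{lem:small}
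and the freedom in $\eta(v)$. The lemma now follows from the Sard--Smale
theorem and the index formula.
\end{proof}

\begin{Remark}\label{rmk:ev}
In the region $|v|>\eps$, this argument applies to solutions in every
homotopy class. It also shows that evaluation of $u$ at an interior point
is a submersion on the universal space of solutions. Indeed, the density of
the right-hand sides makes the universal operator onto even when it is
restricted to the variations of $u$ vanishing at that point.
\end{Remark}

\subsection{Proof of Theorem \ref{thm:coiso}}
By Lemma \ref{lem:areas}, it suffices to show that $\hbar\leq c/2$. Assume
that $\hbar>c/2$. Take
$$
p=k=2,\qquad m_1=\cdots=m_r=1,\qquad m_{r+1}=\cdots=m_n=0 .
$$
Then $V=\C^r$ and $E\leq c$. The generator of $G$ acts by
$u(\zeta)\mapsto u(-\zeta)$ and $v\mapsto-v$, and the map $\Psi$ is odd
with values in $\C$.

Since $2r\geq d+3$, we can fix a real subspace $V'\subset V$ of dimension
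$d+3$. Fix also a chart $\varphi\colon U\to\R^d$ on $\Lambda$ which is onto
$\R^d$. As an additional perturbation, take a small smooth map
$\eta'\colon V'\to\R^d$; no symmetry is required of it. Let $\NN$ be the
set of $(u,v)\in\MM$ such that $v\in V'$, $u(\pm1)\in U$ and
\begin{equation}\label{eq:points}
\varphi(u(1))=\eta'(v),\qquad\varphi(u(-1))=\eta'(-v).
\end{equation}
The group $G$ acts freely on $\NN$. For $v\neq0$, the values $\eta'(v)$ and
$\eta'(-v)$ can be varied independently. Therefore, as in Lemma
\ref{lem:transv}, for generic $(\nu,\eta,\eta')$ the space $\NN$ is a
manifold of dimension
$$
d+(d+3)-2-2d=1,
$$
with boundary on $\{|v|=\eps\}$. We will show that $\NN/G$ is compact and
has an odd number of boundary points, which is impossible.

\subsubsection{The boundary}
We may assume that $\eps$ and $\eta'$ are so small that the following hold
for $|v|=\eps$. If $|\varphi(x)|\leq2$, then $u_{x,v}(\pm1)\in U$ and both
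vectors $\varphi(u_{x,v}(\pm1))-\eta'(\pm v)$ are within distance $1$ of
$\varphi(x)$. Moreover, \eqref{eq:points} has no solutions $u_{x,v}$ for
other $x\in\Lambda$.

Replace the two equations \eqref{eq:points} by their half-sum and their
half-difference. The half-sum is $G$-invariant. The half-difference and the
equation $\Psi(u)=\eta(v)$ are odd. Hence $\p\NN/G$ is the zero set of a
transverse section of the bundle
$$
\R^d\oplus\ell^{\oplus(d+2)}\ \longrightarrow\
\{|\varphi(x)|\leq2\}\times\RP^{d+2},
$$
where $\ell$ is the tautological line bundle. The first component of this
section is within distance $1$ of $\varphi(x)$. So the section is
homotopic, without zeros over $|\varphi(x)|=2$, to
$(\varphi(x),\xi(v))$, where $\xi$ is any transverse section of
$\ell^{\oplus(d+2)}$ over $\RP^{d+2}$. The number of zeros modulo two is
therefore
$$
\langle w_1(\ell)^{d+2},[\RP^{d+2}]\rangle=1 .
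$$

\subsubsection{Compactness}
We take the perturbation so small that Lemma \ref{lem:compact} applies and
$E+C\|\nu\|<2\hbar$. If $Y$ is a point, $\NN$ is compact by that lemma, and
the proof is complete.

In general we must exclude spheres bubbling off at interior points. Suppose
that a sequence in $\NN$ has no convergent subsequence. The total mass is
less than $2\hbar$. Hence, after passing to a subsequence, there is exactly
one bubble. It is a simple sphere $S$ in $Y$, of some area $a$, attached at
an interior point $\zeta_0$. The limit $(u,v)$ has $|v|>\eps$, for
otherwise the total mass would be less than $\hbar$. It solves
\eqref{eq:gromov} with $\mu(u)=-2c_1(S)$, and it satisfies
\eqref{eq:points} because the convergence is smooth near $\p D$. In
addition,
$$
\Psi(u)+a\zeta_0=\eta(v),
$$
and $S$ passes through the $Y$-component of $u(\zeta_0)$.

Simple spheres with one marked point in the class of $S$ form a manifold of
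dimension $\dim Y+2c_1(S)-4$. By Remark \ref{rmk:ev} and the freedom in
$\eta$ and $\eta'$, for generic perturbations the configurations
$(u,v,\zeta_0,S)$ are cut out transversely, for each of the countably many
classes of $S$. They form a manifold of dimension
$$
\big(d-2c_1(S)\big)+(d+3)+2+\big(\dim Y+2c_1(S)-4\big)-\dim Y-2d-2=-1 .
$$
Thus there are no such configurations, and $\NN$ is compact. This proves
the theorem. \qed

\subsection{Proof of Theorem \ref{thm:pi1}}
Now $Y$ is a point, $\Lambda=L$ and $d=n$. Set $q=q(L)$ and $h=n-q$. Choose
a cover $L'$ and a class $\alpha\in H^q(\Gamma;\Z)$ as in the definition of
$q(L)$, where $\Gamma=\pi_1(L')$. By Poincar\'e duality, there is
$\beta\in H^h(L';\Z)$ such that
$$
A:=\langle\alpha\beta,[L']\rangle\neq0 .
$$

The theorem will follow from this claim. \emph{Let $p$ be an odd prime not
dividing $A$, and suppose that}
\begin{equation}\label{eq:m}
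|m|=p+(p-1)h/2\quad\textit{and}\quad m_j<p\ \textit{for all }j .
\end{equation}
\emph{Then $\hbar(L)\leq E/p$.}

\subsubsection{Reduction to the claim}
Suppose first that $\theta_j(1+h/2)\geq1$ for some $j$. Then
\eqref{eq:pi1} follows from the classical bound
$\hbar(L)\leq\max_L\pi|z_j|^2$; see \cite{Ch,Si}. Otherwise, let
$p\to\infty$ and choose $m$ with $|m|=p+(p-1)h/2$ and
$m_j/|m|\to\theta_j$. Then $m_j/p\to\theta_j(1+h/2)<1$, so \eqref{eq:m}
holds for large $p$. The numbers $E/p$ converge to the right-hand side of
\eqref{eq:pi1}.

\subsubsection{An oriented bordism}
Assume that $\hbar(L)>E/p$, and take $k=p$. By Lemmas \ref{lem:compact} and
\ref{lem:transv}, for a small generic perturbation $\MM$ is a compact
manifold of dimension
$$
n+2|m|-2(p-1)=n+2+(p-1)h .
$$
The boundary loop of each $u$ in $\MM$ is contractible in $L$, so it lifts
to every cover of $L$. Let $\MM'$ be the finite cover of $\MM$ whose points
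also record a lift of this loop to $L'$. The group $G$ acts freely on
$\MM'$ by rotating the lifted loop along with $u$.

Consider the space of all smooth discs in $\C^n$ together with a
contractible lift of the boundary loop to $L'$. This space is connected. A
loop in it sweeps out a torus in $L'$, one of whose generators is
contractible. The homology class of such a torus is spherical, so $w_2(L')$
vanishes on it. By Section \ref{sec:index}, the determinant line is
orientable over the whole space. Since $p$ is odd, $G$ preserves its
orientation. The spaces $V$ and $\C^{p-1}$ are complex, and hence
$\MM'/G$ is a compact oriented manifold.

Set $Z=\{|v|=\eps\}/G$. This is a lens space of dimension $2|m|-1$. By
Lemma \ref{lem:transv}, $\p\MM'/G$ is the zero set of a transverse section
of the bundle over $L'\times Z$ associated with the representation
$\C^{p-1}$. Since $L'\times Z$ is connected, the boundary orientation
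agrees with the orientation of this zero set up to one overall sign. Thus
the class of $\p\MM'/G$ in $L'\times Z$ is Poincar\'e dual, up to sign, to
the Euler class of the bundle. Modulo $p$, this Euler class is
$\kappa'b^{p-1}$ with $\kappa'\neq0$.

\subsubsection{A characteristic number}
We define three classes in $H^*(\MM'/G;\F_p)$.

The first is the class $\tau$ of the covering $\MM'\to\MM'/G$.

For the second, note that the lifts of the boundary loop to the universal
cover of $L'$ form a principal $\Gamma$-bundle over $\MM'$. Rotation of the
lifted loop is an action of $G$ on this bundle which commutes with
$\Gamma$. Hence the bundle descends to $\MM'/G$, and $\alpha$ gives a class
$\hat\alpha$ of degree $q$.

For the third, evaluate the lifted boundary loop at the $p$ points of
$G\subset\p D$. This gives an equivariant map $\MM'\to(L')^p$. Pulling back
$P(\beta)$, we obtain a class $\hat\beta$ of degree $ph$.

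On the boundary, the same three constructions make sense over all of
$L'\times Z$. Shrinking $v$ to zero in Lemma \ref{lem:small} deforms
$u_{x,v}$ equivariantly to the constant map $x$. Therefore, on
$L'\times Z$, the class $\hat\alpha$ is the pull-back of $\alpha$ from
$L'$, and $\hat\beta$ is given by \eqref{eq:steenrod}. The omitted terms in
\eqref{eq:steenrod} vanish after multiplication by $\alpha$, because
$q+h=\dim L'$.

The product $\hat\alpha\hat\beta\tau$ has degree $q+ph+1=\dim\p\MM'$. By
\eqref{eq:m}, we have $(p-1)h/2+(p-1)=|m|-1$. Hence
$$
\langle\hat\alpha\hat\beta\tau,[\p\MM'/G]\rangle
=\pm\kappa\kappa'A\,\langle\tau b^{|m|-1},[Z]\rangle\neq0
\quad\text{in }\F_p .
$$
On the other hand, this number is zero, since the class
$\hat\alpha\hat\beta\tau$ extends over $\MM'/G$. This contradiction proves
the claim and the theorem. \qed

\subsection{Proofs of Theorem \ref{thm:ball} and the corollaries}

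\begin{proof}[Proof of Theorem \ref{thm:ball}]
For $n\geq3$, apply Theorem \ref{thm:coiso} with $r=n$. Let $n=2$. By
\cite{Gr}, $H^1(L;\R)\neq0$, so the surface $L$ is aspherical. Theorem
\ref{thm:pi1} then applies with $q(L)=2$ and $\theta_1=\theta_2=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:toric}]
The convex set $\Omega$ is disjoint from the open orthant
$\{x\mid x_j>\delta(\Omega)\text{ for all }j\}$. A separating hyperplane
gives $\theta_j\geq0$ with $\sum\theta_j=1$ and
$\sum\theta_jx_j\leq\delta(\Omega)$ on $\Omega$. Now apply
\eqref{eq:pi1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cpn}]
Let $\hat L\subset\p B^{2n+2}(1)$ be the preimage of $L$ under the Hopf
map. It is a Lagrangian submanifold of $\C^{n+1}$. A holomorphic disc with
boundary on $\hat L$ and area less than one misses the origin, by Lelong's
inequality. It therefore projects to a holomorphic disc in $\CP^n$ with
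boundary on $L$. By Stokes' theorem, the two discs have the same area. Thus
the first assertion follows from Theorem \ref{thm:ball}.

The Hopf bundle is flat over $L$. Its Chern class is therefore torsion on
$L$, and the bundle becomes trivial over a finite cover. It follows that
$q(\hat L)\geq q(L)+1$. If $w_2(L)$ vanishes on $\pi_2(L)$, the same is
true for $\hat L$. Theorem \ref{thm:pi1} with $\theta_j=1/(n+1)$ gives
$$
\hbar(\hat L)\leq\frac{n+2-q(L)}{2n+2}<1,
$$
which proves the second assertion. Finally, when $L$ is monotone, the
Maslov index of a disc is $2n+2$ times its area.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chord}]
We follow Mohnke, \cite{Mo}. Let $\lambda$ be the radial Liouville form and
let $\phi^t$ be the Reeb flow on $\p X$. Suppose that the Legendrian $K$
has no chord of length at most $c/2$. By compactness, it has no chord of
length at most $T$ for some $T>c/2$. Then the map
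$$
K\times(0,1]\times[0,T]\to X,\qquad(x,s,t)\mapsto\sqrt s\,\phi^t(x),
$$
is an embedding, and it pulls $\lambda$ back to $s\,dt$. Choose an embedded
circle $\gamma$ in $(0,1]\times[0,T]$ enclosing an area $a>c/2$. The image
of $K\times\gamma$ is a closed Lagrangian submanifold of $B^{2n}(c)$, and
all of its loops bound areas in $a\Z$. This contradicts Theorem
\ref{thm:ball}.
\end{proof}

\end{document}
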